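\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\rr{\mathbb{R}}
\def\nn{\mathbb{N}}
\def\zz{\mathbb{Z}}
\def\cx{\mathcal{X}}
\def\cl{\mathcal{L}}
\def\ls{\lesssim}
\def\ez{\varepsilon}
\def\M{M^{1,p}(\mathcal{X})}
\def\B{B^1_{p,\infty}(\mathcal{X})}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Endpoint Besov and Triebel--Lizorkin Spaces on Spaces of Homogeneous Type:
Reflexivity Is Equivalent to Rademacher's Theorem for Haj\l asz--Sobolev Spaces
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 46E36; Secondary 30L99, 46B10, 28A75.\endgraf
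{\it Key words and phrases.} space of homogeneous type, Haj\l asz--Sobolev space, Besov space,
reflexivity, Lipschitz differentiability space, rectifiability.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small{\bf Abstract}\quad
The Haj\l asz--Sobolev space $M^{1,p}$, $1<p<\infty$, is the endpoint $s=1$, $q=\infty$ of the Triebel--Lizorkin scale on a metric space of homogeneous type. In this article, we determine exactly when it is reflexive. If Lipschitz functions are differentiable almost everywhere in the sense of Cheeger, then $M^{1,p}$ is reflexive and separable, and approximations of the identity converge weakly in it. In every other case it contains $\ell^\infty$. No Poincar\'e inequality is assumed, and the result extends to arbitrary measures on geometrically doubling spaces. As an application, for any Radon measure $\mu$ on $\rr^n$, the space $M^{1,p}(\rr^n,\mu)$ is reflexive if and only if $\mu$ is a sum of rectifiable measures. We also show that the endpoint Besov space $B^1_{p,\infty}$ either equals Cheeger's Sobolev space or contains $\ell^\infty$.}
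\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Besov and Triebel--Lizorkin spaces were carried from $\rr^n$ to spaces of homogeneous type in several stages. Han and Sawyer \cite{hs} treated Ahlfors regular spaces, and Han, M\"uller and Yang \cite{hmy} treated spaces with a reverse doubling measure. After Auscher and Hyt\"onen \cite{ah} had constructed regular wavelets, Wang, Han, He and Yang \cite{whhy} removed the additional hypotheses. Their spaces have smoothness $|s|<\eta$, where $\eta$ is the H\"older exponent of the wavelets. On a metric space, $\eta$ may be any number less than $1$; see \cite{ht}. In this range one theory serves all underlying spaces. At $s=1$ this is no longer so, and our aim is to find the geometric property that decides what happens there.

\begin{definition}
A \emph{metric measure space} $(\cx,d,\mu)$ is a complete separable metric space with a Borel measure that is finite on bounded sets. It is of \emph{homogeneous type} if $0<\mu(B(x,2r))\le C\mu(B(x,r))$ for all $x$ and $r$. A subset of $\cx$ is \emph{geometrically doubling} if each of its balls can be covered by a fixed number of balls of half the radius. We call $\cx$ \emph{countably doubling} if countably many such subsets cover almost all of $\cx$.
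\end{definition}

Spaces of homogeneous type are countably doubling, and so is $\rr^n$ with any Radon measure. Borel subsets are included by restricting the measure. The following space is due to Haj\l asz \cite{h96}.

\begin{definition}
Let $p\in(1,\infty)$. A measurable function $g\ge0$ is a \emph{gradient} of $f$ if
$$|f(x)-f(y)|\le d(x,y)[g(x)+g(y)]$$
for all $x,y$ outside a null set. The Banach space $\M$ consists of all $f\in L^p(\cx)$ with a gradient in $L^p(\cx)$. Its norm is $\|f\|_p+\inf_g\|g\|_p$.
\end{definition}

This space is the member $M^1_{p,\infty}$ of the scale $M^s_{p,q}$ of Koskela, Yang and Zhou \cite{kyz}. For $s\in(0,\eta)$, Alvarado, Wang, Yang and Yuan \cite{awyy} identified that scale, under mild hypotheses, with the Triebel--Lizorkin scale of \cite{whhy}. Two opposite behaviors occur at the endpoint. On $\rr^n$ one has $M^{1,p}=W^{1,p}=F^1_{p,2}$, so the fine index drops from $\infty$ to $2$ and the space is reflexive. On $(\rr^n,|x-y|^s)$ with $s<1$ one has $M^{1,p}=F^s_{p,\infty}$, which is neither reflexive nor separable.

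Whether $\M$ is reflexive or separable is thus a basic question about the pair $(d,\mu)$; see the survey \cite{h03}. The answer is positive on spaces of homogeneous type with a $p$-Poincar\'e inequality, by the work of Cheeger \cite{ch}, Shanmugalingam \cite{sh}, and Keith and Zhong \cite{kz}. It is also positive on Euclidean domains with the measure density property, where $M^{1,p}$ is a quotient of $W^{1,p}(\rr^n)$; see \cite{hkt}. Rissanen \cite{ri} showed that it is negative on certain self-similar Cantor sets. The theorem of Ambrosio, Colombo and Di Marino \cite{acd}, that Sobolev spaces defined by upper gradients are reflexive on all doubling spaces, therefore does not extend to $M^{1,p}$. To our knowledge, no necessary and sufficient condition has been known.

We show that the condition is Rademacher's theorem, in the form introduced by Cheeger \cite{ch} and studied by Keith \cite{ke} and Bate \cite{ba}.

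\begin{definition}\label{def-r}
Let $\varphi:\cx\to\rr^n$ be Lipschitz and $x\in L\subset\cx$. A function $f$ is \emph{differentiable at $x$ along $L$} with respect to $\varphi$ if, for some $a\in\rr^n$,
$$f(y)-f(x)-a\cdot[\varphi(y)-\varphi(x)]=o(d(x,y))\quad\text{as}\quad L\ni y\to x.$$
Consider countable families of Borel sets $U_i$, covering almost all of $\cx$, and Lipschitz maps $\varphi_i:\cx\to\rr^{n_i}$ with $n_i\ge0$.
\begin{enumerate}
\item[(i)] $\cx$ is a \emph{Lipschitz differentiability space} if there is such a family for which every Lipschitz function is differentiable along $\cx$ with respect to $\varphi_i$, with a unique $a$, at almost every point of $U_i$.
\item[(ii)] $\cx$ has the \emph{Rademacher property} if there is such a family for which the following holds. For every Lipschitz $f$ and every $i$, almost all of $U_i$ is covered by countably many compact sets $L$ such that $f$ is differentiable along $L$ with respect to $\varphi_i$ at every point of $L$.
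\end{enumerate}
\end{definition}

The two notions agree on spaces of homogeneous type (Lemma \ref{porous}). On such a space, an \emph{approximation of the identity of order $1$} is a sequence $\{S_k\}_{k\ge0}$ of integral operators whose kernels vanish for $d(x,y)\ge C2^{-k}$, satisfy $\int S_k(x,y)\,d\mu(y)=1$, and obey
$$|S_k(x,y)|\le\frac{C}{\mu(B(x,2^{-k}))},\qquad
|S_k(x,y)-S_k(x',y)|\le\frac{C2^kd(x,x')}{\mu(B(x,2^{-k}))}$$
whenever $d(x,x')\le2^{-k}$. The operators $P_j$ in Section \ref{s-besov} are an example. Our main result is the following.

\begin{theorem}\label{main}
Let $\cx$ be a metric measure space of homogeneous type, $p\in(1,\infty)$, and $\{S_k\}_{k\ge0}$ an approximation of the identity of order $1$. The following statements are equivalent:
\begin{enumerate}
\item[\rm(i)] $\cx$ is a Lipschitz differentiability space;
\item[\rm(ii)] $\M$ is reflexive;
\item[\rm(iii)] $\M$ is separable;
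\item[\rm(iv)] $\M$ has no subspace isomorphic to $c_0$;
\item[\rm(v)] $\M$ has no subspace isomorphic to $\ell^\infty$;
\item[\rm(vi)] $S_kf\to f$ weakly in $\M$ for every $f\in\M$.
\end{enumerate}
\end{theorem}

In particular, none of these properties depends on $p$. By (vi), the Littlewood--Paley decomposition $f=S_0f+\sum_{k\ge1}(S_k-S_{k-1})f$ holds weakly in the endpoint space precisely when Rademacher's theorem holds. Any wavelet basis of $\M$, and any characterization of it by a linear square function, forces Rademacher's theorem. For a quasi-metric $d$ such that $d^\eta$ is comparable to a metric, the theorem applies to $M^\eta_{p,\infty}$ after passing to that metric.

Theorem \ref{main} follows from a result in which the measure need not be doubling.

\begin{theorem}\label{general}
Let $\cx$ be a metric measure space and $p\in(1,\infty)$.
\begin{enumerate}
\item[\rm(i)] If $\cx$ has the Rademacher property, then $\M$ is reflexive and separable.
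\item[\rm(ii)] If $\cx$ is countably doubling and does not have the Rademacher property, then $\M$ has a subspace isomorphic to $\ell^\infty$.
\end{enumerate}
\end{theorem}

A set $S\subset\cx$ is \emph{porous} if $\limsup_{y\to x}\dist(y,S)/d(x,y)>0$ for every $x\in S$. A measure on $\rr^n$ is \emph{$k$-rectifiable} if it is absolutely continuous with respect to $\mathcal H^k$ restricted to a countably $k$-rectifiable set.

\begin{corollary}\label{cor}
Let $p\in(1,\infty)$.
\begin{enumerate}
\item[\rm(i)] A metric measure space $\cx$ is a Lipschitz differentiability space if and only if its porous sets are null and $\M$ is reflexive.
\item[\rm(ii)] Let $\mu$ be a Radon measure on $\rr^n$. If $\mu=\sum_{k=0}^n\mu_k$ with each $\mu_k$ being $k$-rectifiable, then $M^{1,p}(\rr^n,\mu)$ is reflexive and separable. Otherwise it has a subspace isomorphic to $\ell^\infty$.
\end{enumerate}
\end{corollary}

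For instance, $M^{1,p}(\Omega)$ is reflexive for every Borel set $\Omega\subset\rr^n$ with Lebesgue measure, however irregular. It contains $\ell^\infty$ for every Ahlfors regular measure of non-integer dimension in $\rr^n$. Part (ii) combines our theorems with a result of Marchese and Merlo \cite{mm}, which rests on the work of Alberti and Marchese \cite{am} and De Philippis and Rindler \cite{dr}.

The Besov endpoint obeys a similar dichotomy, governed by a different condition. On a space of homogeneous type, for $k\ge0$, put
$$E_k(f):=2^k\left[\int_\cx\frac1{\mu(B(x,2^{-k}))}\int_{B(x,2^{-k})}|f(x)-f(y)|^p\,d\mu(y)\,d\mu(x)\right]^{1/p}.$$
The space $\B$ is defined by the norm $\|f\|_p+\sup_{k\ge0}E_k(f)$. Cheeger's space $H^{1,p}(\cx)$ is defined by the norm $\|f\|_p+\inf\liminf_n\|\ell_\cx f_n\|_p$. Here the infimum is over all sequences of boundedly supported Lipschitz functions $f_n\to f$ in $L^p(\cx)$, and $\ell_\cx$ is the slope defined in \eqref{slope} below.

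\begin{theorem}\label{besov}
Let $\cx$ be a metric measure space of homogeneous type and $p\in(1,\infty)$. The following statements are equivalent:
\begin{enumerate}
\item[\rm(i)] $\B$ is reflexive;
\item[\rm(ii)] $\B$ is separable;
\item[\rm(iii)] $\B$ has no subspace isomorphic to $\ell^\infty$;
\item[\rm(iv)] there is a $C$ such that $\sup_kE_k(f)\le C[\|f\|_p+\liminf_kE_k(f)]$ for all $f\in L^p(\cx)$;
\item[\rm(v)] $\B=H^{1,p}(\cx)$.
\end{enumerate}
\end{theorem}

Condition (iv) is a form of the weak monotonicity hypothesis in the theory of Korevaar--Schoen spaces. That such a hypothesis gives reflexivity and separability is known; see Baudoin \cite{bau} and also Alvarado, Haj\l asz and Mal\'y \cite{ahm}. The point of Theorem \ref{besov} is that it is necessary.

The proof of Theorem \ref{general} turns on a property that we call stability: a bounded sequence of Lipschitz functions whose values and differentials tend to zero also has small Lipschitz constants on large sets. If stability fails, we add functions living on separated ranges of scales and obtain $\ell^\infty$. Sums of this type were used by Bate \cite{ba} and Schioppa \cite{sc} to construct non-differentiable functions. If stability holds, we use Dvoretzky's theorem to show that the differentials span finite-dimensional spaces, and reflexivity follows. The notion of independence in Section \ref{s-diff} is adapted from \cite{ch,ke}, and the use of a single scale in a doubling space to control differentials goes back to \cite{ch,ke,acd}.

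The article is arranged as follows. Section \ref{s-diff} sets up a differential calculus that needs no density theorem. Section \ref{s-stab} introduces stability and describes the consequences of its failure. Section \ref{s-dim} proves that stability implies the Rademacher property on countably doubling spaces. Section \ref{s-refl} contains the proofs of Theorems \ref{main} and \ref{general} and of Corollary \ref{cor}. Section \ref{s-besov} treats the Besov endpoint.

We end this section with our notation. Functions are real-valued, and $\|\cdot\|_p$ is the norm of $L^p(\cx)$. We write $A\ls B$ for $A\le CB$. The Lipschitz constant of $f|_L$ is $\Lip(f;L)$, and the \emph{slope of $f$ along $L$} is
\begin{equation}\label{slope}
\ell_Lf(x):=\limsup_{L\ni y\to x}\frac{|f(y)-f(x)|}{d(x,y)},
\end{equation}
with the value $0$ at isolated points of $L$. A measurable set $A$ is \emph{exhausted} by compact sets with a given property if countably many such subsets of $A$ cover almost all of $A$. All the properties we use pass to compact subsets. Since $\mu$ is inner regular, the sets can then be taken disjoint, and finitely many such properties can be imposed at once.

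\section{Differentials}\label{s-diff}

In this section, $\cx$ is any metric measure space. Let $\cl$ be the vector space of all measurable $f$ such that $\cx$ is exhausted by compact sets on which $f$ is Lipschitz. It contains the Lipschitz functions and $\M$. For $f\in\cl$, let $|Df|$ be the essential infimum, over all compact sets $L$, of the functions equal to $\Lip(f;L)$ on $L$ and to $\infty$ elsewhere. If $f$ is given only on a compact set $K$, we define $|Df|$ on $K$ by using compact subsets of $K$.

\begin{lemma}\label{basic}
Let $f,h\in\cl$ and $t>0$.
\begin{enumerate}
\item[\rm(i)] $|Df|\le\Lip(f;L)$ almost everywhere on each compact set $L$. The set $\{|Df|<t\}$ is exhausted by compact sets $L$ with $\Lip(f;L)<t$.
\item[\rm(ii)] Almost everywhere, $|D(f+h)|\le|Df|+|Dh|$ and $|D(cf)|=|c||Df|$ for each $c\in\rr$, and $|Df|\le2g$ for each gradient $g$ of $f$. Moreover, $|Df|=|Dh|$ almost everywhere on $\{f=h\}$.
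\item[\rm(iii)] Let $\mu(A)<\infty$, $|Df|<t$ on $A$, and $\kappa>0$. Then there are a compact set $L\subset A$ and a $\rho>0$ such that $\mu(A\setminus L)<\kappa$ and $|f(x)-f(y)|\le td(x,y)$ for all $x,y\in L$ with $d(x,y)\le\rho$.
\item[\rm(iv)] If $f$ is Lipschitz on a compact set $L$, then $|Df|\le\ell_Lf$ almost everywhere on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
An essential infimum is realized by a countable subfamily, which gives (i). Part (ii) follows from (i) by intersecting compact sets and using rational values of $t$. For the bound by $2g$, note that $f$ is $2t$-Lipschitz on $\{g\le t\}$ minus a null set.

For (iii), use (i) to choose finitely many disjoint compact subsets of $A$, on each of which $f$ is $t$-Lipschitz, whose union $L$ has $\mu(A\setminus L)<\kappa$. Take $\rho$ smaller than their mutual distances.

For (iv), let $L_{t,k}$ be the set of all $x\in L$ such that $|f(y)-f(x)|\le td(x,y)$ whenever $y\in L$ and $d(x,y)<1/k$. This set is compact, and $f$ is $t$-Lipschitz on its subsets of diameter less than $1/k$. Hence $|Df|\le t$ almost everywhere on $L_{t,k}$. The sets $L_{t,k}$, $k\in\nn$, cover $\{x\in L:\ell_Lf(x)<t\}$, and (iv) follows.
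\end{proof}

Let $\psi=(\psi_1,\dots,\psi_n)\in\cl^n$. By Lemma \ref{basic}(ii), for almost every $x$ the function $\lambda\mapsto|D(\lambda\cdot\psi)|(x)$ on $\mathbb Q^n$ extends uniquely to a seminorm $\|\lambda\|_{\psi,x}$ on $\rr^n$. It is measurable in $x$ and, for each fixed $\lambda\in\rr^n$, equals $|D(\lambda\cdot\psi)|(x)$ almost everywhere. If $\psi$ is Lipschitz and $L$ is compact, Lemma \ref{basic}(iv) and continuity in $\lambda$ show that, for almost every $x\in L$,
\begin{equation}\label{semi}
\|\lambda\|_{\psi,x}\le\ell_L(\lambda\cdot\psi)(x)\quad\text{for all }\lambda\in\rr^n.
\end{equation}
We call $\psi$ \emph{independent at $x$} if $\|\cdot\|_{\psi,x}$ is a norm. The empty tuple is independent, and subtuples of independent tuples are independent. Let $n_\mu$ be the essential supremum of the functions $n\mathbf 1_{\{x:\ \psi\text{ is independent at }x\}}$ over all $n\ge0$ and all Lipschitz maps $\psi:\cx\to\rr^n$. By McShane's extension theorem and the last assertion of Lemma \ref{basic}(ii), allowing all $\psi\in\cl^n$ gives the same function.

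\begin{lemma}\label{charts}
The space $\cx$ has the Rademacher property if and only if $n_\mu<\infty$ almost everywhere. In that case there are disjoint Borel sets $U_i$ covering almost all of $\cx$, Lipschitz maps $\varphi_i:\cx\to\rr^{n_i}$ independent on $U_i$, and a linear map $f\mapsto df$ on $\cl$, with $df$ measurable and $\rr^{n_i}$-valued on $U_i$, such that:
\begin{enumerate}
\item[\rm(i)] $|Df|(x)=\|df(x)\|_{\varphi_i,x}$ for almost every $x\in U_i$;
\item[\rm(ii)] $U_i$ is exhausted by compact sets $L$ such that $f$ is differentiable along $L$ with respect to $\varphi_i$ at every $x\in L$, with $a=df(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume the Rademacher property, with data $(U_i,\varphi_i)$, and let $\psi:\cx\to\rr^{n_i+1}$ be Lipschitz. Exhaust $U_i$ by compact sets $L$ along which all components of $\psi$ are differentiable. At each $x\in L$, their $n_i+1$ derivatives are linearly dependent in $\rr^{n_i}$. So $\ell_L(\lambda\cdot\psi)(x)=0$ for some $\lambda\ne0$. By \eqref{semi}, $n_\mu\le n_i$ almost everywhere on $U_i$.

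Conversely, assume that $n_\mu<\infty$ almost everywhere. The essential supremum is realized by a countable family. Hence almost all of $\cx$ splits into Borel sets $U_i$ on which $n_\mu=n_i$ and some Lipschitz map $\varphi_i:\cx\to\rr^{n_i}$ is independent.

Let $f\in\cl$. For almost every $x\in U_i$, the tuple $(\varphi_i,f)$ is not independent at $x$, while $\varphi_i$ is. So there is a unique vector $df(x)$ such that $\|(-df(x),1)\|_{(\varphi_i,f),x}=0$. It is measurable in $x$, being the unique zero of a function that is measurable in $x$ and continuous in the other variable. Applying uniqueness within a tuple $(\varphi_i,f,h)$ shows that $f\mapsto df$ is linear. For every $\lambda\in\mathbb Q^{n_i}$ and almost every $x\in U_i$,
\begin{equation}\label{dist}
|D(f-\lambda\cdot\varphi_i)|(x)=\|df(x)-\lambda\|_{\varphi_i,x}\le\Lip(\varphi_i;\cx)|df(x)-\lambda|.
\end{equation}
The case $\lambda=0$ is (i).

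To prove (ii), let $A\subset U_i$ have finite measure, let $\kappa>0$, and put $b:=\Lip(\varphi_i;\cx)$. Fix $k\in\nn$. By \eqref{dist} and Lemma \ref{basic}(i), $A$ is exhausted by compact sets on each of which, for some rational $\lambda$, we have $|df-\lambda|<1/k$ and $f-\lambda\cdot\varphi_i$ is $(b+1)/k$-Lipschitz. Let $L_k$ be a finite disjoint union of such sets with $\mu(A\setminus L_k)<2^{-k}\kappa$. For all sufficiently close $x,y\in L_k$,
$$|f(y)-f(x)-df(x)\cdot[\varphi_i(y)-\varphi_i(x)]|\le\frac{2b+1}k\,d(x,y).$$
The set $L:=\bigcap_kL_k$ therefore has the property in (ii), and $\mu(A\setminus L)<\kappa$. This proves (ii), which in turn gives the Rademacher property.
\end{proof}

From now on we regard each $\rr^{n_i}$ as a subspace of $\ell^2$. By Lemma \ref{charts}(i), there is a finite measurable function $C(x)$, independent of $f$, such that almost everywhere
\begin{equation}\label{equiv}
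|Df|(x)\le C(x)|df(x)|\quad\text{and}\quad|df(x)|\le C(x)|Df|(x).
\end{equation}

\begin{lemma}\label{porous}
Every Lipschitz differentiability space has the Rademacher property. The converse holds if porous sets are null, and in particular on spaces of homogeneous type.
\end{lemma}

\begin{proof}
The first assertion follows from inner regularity. Suppose that porous sets are null, and let $L$ be compact. The points $x\in L$ with $\limsup_{y\to x}\dist(y,L)/d(x,y)>0$ form a porous set. At any other $x\in L$, replacing $y$ by a nearest point of $L$ shows that $\ell_Lh(x)=\ell_\cx h(x)$ for all Lipschitz $h$. Apply this to $h:=f-df(x)\cdot\varphi_i$ and the sets $L$ in Lemma \ref{charts}(ii). We find that $f$ is differentiable along $\cx$ almost everywhere. The derivative is unique by \eqref{semi} and the independence of $\varphi_i$.

On a space of homogeneous type, no point of a porous set is a density point of its closure. Hence porous sets are null by the Lebesgue density theorem.
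\end{proof}

\section{Stability and copies of $\ell^\infty$}\label{s-stab}

In this section, $\cx$ is still arbitrary. For a function $f$ on a compact set $K$, let
$$\Lambda_K(f):=\inf\{\ez>0:\ \mu(K\setminus L)\le\ez\text{ and }\Lip(f;L)\le\ez\text{ for some compact }L\subset K\}.$$

\begin{definition}
The space $\cx$ is \emph{stable} if $\Lambda_K(f_n)\to0$ whenever $K$ is compact and the functions $f_n:K\to\rr$ satisfy
$$\sup_n\Lip(f_n;K)<\infty,\qquad\sup_K|f_n|\to0,\qquad|Df_n|\to0\text{ in measure on }K.$$
\end{definition}

\begin{proposition}\label{unstable}
Suppose that $\cx$ is not stable, and let $p\in(1,\infty)$. Then $\M$ has a subspace isomorphic to $\ell^\infty$, and $\cx$ does not have the Rademacher property.
\end{proposition}

\begin{proof}
Let $K$ and $\{f_n\}$ violate stability. After multiplying by a constant and passing to a subsequence, we may assume that $\Lip(f_n;K)\le1$ and that, for some $c\in(0,1)$ and all $n$,
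\begin{equation}\label{bad}
\Lip(f_n;L)>c\quad\text{for every compact }L\subset K\text{ with }\mu(K\setminus L)\le c.
\end{equation}
Put $\sigma_n:=\sup_K|f_n|>0$. By McShane's theorem and truncation, extend $f_n$ to a $1$-Lipschitz function on $\cx$ with $|f_n|\le[\sigma_n-\dist(\cdot,K)]_+$. We proceed in four steps.

\emph{Step 1) Separating the scales.}
Let $\ez_j:=2^{-j-2}c$ for $j\in\nn$, so that $\sum_j\ez_j=c/4$, and let $\rho_0:=1$. Given $\rho_{j-1}$, choose $n$ so large that $2\sigma_n\le\ez_j\rho_{j-1}$ and that each of the sets
$$\{0<\dist(\cdot,K)<\sigma_n\}\quad\text{and}\quad\{x\in K:\ |Df_n|(x)\ge\ez_j\}$$
has measure less than $\ez_j/3$. Put $h_j:=f_n$. Lemma \ref{basic}(iii) gives a compact set $K_j\subset K$ with $\mu(K\setminus K_j)<2\ez_j/3$ and a number $\rho_j\in(0,\sigma_n)$ such that $|h_j(x)-h_j(y)|\le\ez_jd(x,y)$ for $x,y\in K_j$ with $d(x,y)\le\rho_j$. Note that $\rho_j<\rho_{j-1}/2$. Let
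$$Z_j:=(K\setminus K_j)\cup\{0<\dist(\cdot,K)<\sigma_n\}.$$
Then $\mu(Z_j)<\ez_j$, and we claim that
\begin{equation}\label{flat}
|h_j(x)-h_j(y)|\le\ez_jd(x,y)\quad\text{if }x,y\notin Z_j\text{ and }d(x,y)\notin(\rho_j,\rho_{j-1}].
\end{equation}
For $d(x,y)>\rho_{j-1}$, this follows from $2\sigma_n\le\ez_j\rho_{j-1}$. If $d(x,y)\le\rho_j<\sigma_n$, then either both points lie in $K_j$, or both are at distance at least $\sigma_n$ from $K$, where $h_j$ vanishes. This proves \eqref{flat}.

\emph{Step 2) The upper bound.}
For $a\in\ell^\infty$, let $Ta:=\sum_ja_jh_j$. The series converges uniformly, $|Ta|\le\|a\|_\infty$, and $Ta$ vanishes outside $W:=\{\dist(\cdot,K)\le1\}$. The intervals $(\rho_j,\rho_{j-1}]$ are disjoint and each $h_j$ is $1$-Lipschitz. So \eqref{flat} gives
$$|Ta(x)-Ta(y)|\le\|a\|_\infty d(x,y)\Big\{1+\frac c4+\sum_j[\mathbf 1_{Z_j}(x)+\mathbf 1_{Z_j}(y)]\Big\}.$$
Thus $\|a\|_\infty(2\cdot\mathbf 1_W+\sum_j\mathbf 1_{Z_j})$ is a gradient of $Ta$. Since $\sum_j\ez_j^{1/p}<\infty$, the linear map $T:\ell^\infty\to\M$ is bounded.

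\emph{Step 3) The lower bound.}
Let $K':=\bigcap_jK_j$. Then $\mu(K\setminus K')<c/4$, and $K'$ meets no $Z_j$. Let $L\subset K'$ be compact with $\mu(K'\setminus L)\le c/2$. By \eqref{bad}, for each $j$ there are $x,y\in L$ with $|h_j(x)-h_j(y)|>cd(x,y)$. By \eqref{flat}, their distance lies in $(\rho_j,\rho_{j-1}]$. Applying \eqref{flat} to all other indices, we obtain
\begin{equation}\label{lower}
0<d(x,y)\le\rho_{j-1}\quad\text{and}\quad|Ta(x)-Ta(y)|\ge c\Big(|a_j|-\frac{\|a\|_\infty}4\Big)d(x,y).
\end{equation}
In particular, $\Lip(Ta;L)\ge3c\|a\|_\infty/4$.

Let $a\ne0$ and let $g$ be a gradient of $Ta$. Then $g>c\|a\|_\infty/4$ on a subset of $K'$ of measure at least $c/2$. Otherwise, inner regularity would give a set $L$ as above with $\Lip(Ta;L)\le c\|a\|_\infty/2$. Hence $\|g\|_p\ge(c/4)(c/2)^{1/p}\|a\|_\infty$, and $T$ is an isomorphic embedding.

\emph{Step 4) Failure of the Rademacher property.}
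Suppose that $a\in\{-1,0,1\}^{\nn}$ has infinitely many non-zero terms. We claim that
\begin{equation}\label{sep}
\mu(\{x\in K':\ |D(Ta)|(x)\ge c/2\})\ge c/2.
\end{equation}
If not, Lemma \ref{basic}(iii) gives a set $L$ as in Step 3 and a $\rho>0$ such that $|Ta(x)-Ta(y)|\le cd(x,y)/2$ for $x,y\in L$ with $d(x,y)\le\rho$. This contradicts \eqref{lower} for any $j$ with $|a_j|=1$ and $\rho_{j-1}\le\rho$.

Choose uncountably many sets $A\subset\nn$ whose pairwise symmetric differences are infinite. Suppose that $\cx$ has the Rademacher property. The measurable maps $K'\to\ell^2$ form a separable metric space under convergence in measure. So there are distinct sets $A_k$ in our family for which $d(T\mathbf 1_{A_k})$ converges in measure on $K'$. By \eqref{equiv}, $|DT(\mathbf 1_{A_k}-\mathbf 1_{A_{k+1}})|\to0$ in measure on $K'$. This contradicts \eqref{sep} and completes the proof of Proposition \ref{unstable}.
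\end{proof}

\section{Stability and finite dimensionality}\label{s-dim}

This section contains the only step in the proof of Theorem \ref{general} that uses a doubling hypothesis.

\begin{proposition}\label{finite}
If $\cx$ is countably doubling and stable, then it has the Rademacher property.
\end{proposition}

The proof requires two lemmas. The first relies on Dvoretzky's theorem (see \cite{ms}): for every $m$ there is an $N$ such that, for every norm $\|\cdot\|$ on $\rr^N$, some linear map $A:\rr^m\to\rr^N$ satisfies $|a|\le\|Aa\|\le2|a|$ for all $a\in\rr^m$. Here $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{dvor}
Suppose that $n_\mu=\infty$ on a compact set $K$, and let $m\in\nn$. Then $K$ is exhausted by compact sets $L$ for which there is an $18$-Lipschitz map $F=(F_1,\dots,F_m):L\to(\rr^m,|\cdot|)$ with $|DF_i|\ge1$ almost everywhere on $L$ for each $i$.
\end{lemma}

\begin{proof}
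Let $N$ be given by Dvoretzky's theorem. Almost all of $K$ is covered by countably many Borel sets on each of which some Lipschitz map $\psi:\cx\to\rr^N$ is independent. There is a countable family of norms on $\rr^N$ such that every norm is within a factor $2$ of one of them. After subdividing, we may thus assume that on each set
$$\tfrac12\|\lambda\|\le\|\lambda\|_{\psi,x}\le2\|\lambda\|$$
for one fixed norm $\|\cdot\|$. Take $A$ for this norm and define $F$ by $a\cdot F:=2(Aa)\cdot\psi$. Then, for each $a\in\rr^m$, we have $|a|\le|D(a\cdot F)|\le8|a|$ almost everywhere on the set.

By Lemma \ref{basic}(i), the set is exhausted by compact sets $L$ such that $\Lip(a\cdot F;L)\le9$ for all $a$ in a fixed finite $1/2$-net of the unit sphere. The finite number $b:=\sup_{|a|=1}\Lip(a\cdot F;L)$ satisfies $b\le9+b/2$. Hence $b\le18$, which proves the lemma.
\end{proof}

We recall a standard partition of unity. Let $Y$ be geometrically doubling, $r>0$, and $Z$ a maximal $r$-separated subset of $Y$. Normalizing the functions $[2-d(\cdot,z)/r]_+$ gives functions $\theta_z\ge0$ on $Y$, $z\in Z$, such that
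\begin{equation}\label{pou}
\sum_{z\in Z}\theta_z=1,\quad\theta_z=0\text{ outside }B(z,2r),\quad\Lip(\theta_z;Y)\le\frac Cr,\quad\#[Z\cap B(x,3r)]\le C
\end{equation}
for all $x\in Y$. The constant $C$ depends only on the doubling constant of $Y$.

\begin{lemma}\label{witness}
Let $K$ be compact and geometrically doubling. There is a constant $C_0\ge1$, depending only on the doubling constant of $K$, with the following property. Let $m>C_0$, let $L\subset K$ and $F$ be as in Lemma \ref{dvor} with $\mu(L)>0$, and let $\sigma>0$. Then there is a function $h:L\to\rr$ such that
$$|h|\le\sigma,\qquad\Lip(h;L)\le C_0,\qquad\int_L|Dh|^2\,d\mu\le\frac{C_0}m\mu(L),$$
and $\Lip(h;L')>1/4$ for every compact set $L'\subset L$ with $\mu(L')\ge\mu(L)/2$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $m$. For $r>0$, take \eqref{pou} on $Y:=L$ and put $F^r:=\sum_zF(z)\theta_z$. Then $|F^r-F|\le36r$. If $x,y\in L$ and $d(x,y)\le r$, then
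$$F_i^r(x)-F_i^r(y)=\sum_{z\in Z\cap B(x,3r)}[F_i(z)-F_i(x)][\theta_z(x)-\theta_z(y)].$$
It follows that
$$|F_i^r(x)-F_i^r(y)|\ls d(x,y)G_i(x),\quad\text{where}\quad G_i(x):=\frac1r\sum_{z\in Z\cap B(x,3r)}|F_i(z)-F_i(x)|.$$
The last sum has boundedly many terms, and $F$ is $18$-Lipschitz for the Euclidean norm. Hence $\sum_{i=1}^mG_i(x)^2\ls1$. For $d(x,y)>r$ we have $|F^r(x)-F^r(y)|\le90d(x,y)$. Using Lemma \ref{basic}(iv), we conclude that, for some constant $C_1\ge1$,
$$\Lip(F_i^r;L)\le C_1\quad\text{and}\quad\sum_{i=1}^m\int_L|DF_i^r|^2\,d\mu\le C_1\mu(L).$$
By the pigeonhole principle, there are an index $i$ and a sequence $r_k\to0$ such that $u_k:=F_i^{r_k}$ satisfies
\begin{equation}\label{small}
\int_L|Du_k|^2\,d\mu\le\frac{C_1}m\mu(L)\quad\text{for all }k.
\end{equation}
Put $u:=F_i$ and $C_0:=8C_1$. Fix $k$ such that $72r_l\le\sigma$ for all $l\ge k$.

By \eqref{small} and $m>8C_1$, the set $\{|Du_k|>1/2\}$ has measure less than $\mu(L)/2$. Since $|Du|\ge1$, we obtain
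\begin{equation}\label{big}
\mu(\{x\in L:\ |D(u-u_k)|(x)\ge1/2\})>\mu(L)/2.
\end{equation}
We claim that $h:=u_l-u_k$ has the last property in the lemma for some $l>k$. Otherwise, for each $l>k$, there is a compact set $L_l\subset L$ with $\mu(L_l)\ge\mu(L)/2$ and $\Lip(u_l-u_k;L_l)\le1/4$. A subsequence of these sets converges in the Hausdorff metric to a compact set $L_\infty$. Each neighborhood of $L_\infty$ contains some $L_l$, so $\mu(L_\infty)\ge\mu(L)/2$. Since $u_l\to u$ uniformly, $\Lip(u-u_k;L_\infty)\le1/4$. By Lemma \ref{basic}(i), this contradicts \eqref{big}.

For this $l$, we also have $|h|\le\sigma$ and $\Lip(h;L)\le2C_1$, and \eqref{small} gives $\int_L|Dh|^2\,d\mu\le4C_1\mu(L)/m$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Suppose that the Rademacher property fails. By Lemma \ref{charts}, $n_\mu=\infty$ on a set of positive measure. The closure of a geometrically doubling set is geometrically doubling. So there is a compact geometrically doubling set $K$, with $\mu(K)>0$, on which $n_\mu=\infty$.

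Fix an integer $m>C_0$. Choose finitely many disjoint compact sets $L_1,\dots,L_J\subset K$ of positive measure as in Lemma \ref{dvor}, with total measure at least $(1-1/m)\mu(K)$. Choose $\sigma\in(0,1/m)$ so that $2\sigma$ is less than their mutual distances. On each $L_j$, take the function given by Lemma \ref{witness}. Together these form a $C_0$-Lipschitz function on $\bigcup_jL_j$. Extend it to a $C_0$-Lipschitz function $H_m$ on $K$ with $|H_m|\le1/m$. Since
$$\int_{\bigcup_jL_j}|DH_m|^2\,d\mu\le\frac{C_0}m\mu(K)\quad\text{and}\quad\mu\Big(K\setminus\bigcup_jL_j\Big)\le\frac{\mu(K)}m,$$
we have $|DH_m|\to0$ in measure on $K$ as $m\to\infty$.

On the other hand, let $L'\subset K$ be compact with $\Lip(H_m;L')\le1/4$. Then $\mu(L'\cap L_j)<\mu(L_j)/2$ for each $j$, so $\mu(K\setminus L')\ge\mu(K)/4$. Therefore $\Lambda_K(H_m)\ge\min\{1,\mu(K)\}/4$ for all $m$, and $\cx$ is not stable. This proves Proposition \ref{finite}.
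\end{proof}

\section{Reflexivity of Haj\l asz--Sobolev spaces}\label{s-refl}

In this section, we prove Theorems \ref{main} and \ref{general} and Corollary \ref{cor}. We first show that stability gives a dominated convergence theorem in $\M$.

\begin{lemma}\label{dct}
Suppose that $\cx$ is stable. Let $g\in L^p(\cx)$ be a gradient of every $f_n$, with $|f_n|\le g$. If $f_n\to0$ and $|Df_n|\to0$ almost everywhere, then $f_n\to0$ in $\M$.
\end{lemma}

\begin{proof}
Clearly $\|f_n\|_p\to0$. Let $\ez>0$. Choose a ball $B=B(x_0,R)$ and a number $t>0$ such that
$$\|g\mathbf 1_{\cx\setminus B}\|_p<\ez\quad\text{and}\quad\|g\mathbf 1_{\{g>t\}}\|_p<\ez.$$
Put $B':=B(x_0,R+1)$ and $\ez':=\ez[1+\mu(B')]^{-1/p}$. Choose a compact subset $K$ of $B'\cap\{g\le t\}$ that avoids all the exceptional null sets and omits a set of measure less than $(\ez/t)^p$. On $K$, the $f_n$ are $2t$-Lipschitz and tend to $0$ pointwise, hence uniformly. By stability, for large $n$ there is a compact set $L_n\subset K$ with
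$$\mu(K\setminus L_n)<(\ez/t)^p\quad\text{and}\quad\Lip(f_n;L_n)\le\ez'.$$
We claim that
$$g_n:=|f_n|+g\mathbf 1_{\cx\setminus B}+\ez'\mathbf 1_{B'}+(g+t)\mathbf 1_{B'\setminus L_n}$$
is a gradient of $f_n$. The first term handles the pairs $x,y$ with $d(x,y)\ge1$, and the second handles the pairs with both points outside $B$. In every other case both points lie in $B'$. If both lie in $L_n$, the third term suffices. If $y\notin L_n$ and $x\in L_n$, then $g(x)+g(y)\le t+g(y)\le g_n(y)$. If neither lies in $L_n$, then $g\le g_n$ at both points. This proves the claim.

Since $g+t\le2g$ on $\{g>t\}$ and $g+t\le2t$ elsewhere, the last term of $g_n$ has norm at most $6\ez$. Hence $\limsup_n\|g_n\|_p\le8\ez$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
In (ii), Proposition \ref{finite} shows that $\cx$ is not stable, and Proposition \ref{unstable} then gives a copy of $\ell^\infty$.

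To prove (i), note that $\cx$ is stable by Proposition \ref{unstable}. We use \v Smulian's criterion: a Banach space is reflexive if every decreasing sequence of non-empty bounded closed convex sets has a common point. Let $\{\mathcal C_n\}$ be such a sequence in $\M$. Choose $f_n\in\mathcal C_n$ and gradients $g_n\ge|f_n|$ that are bounded in $L^p(\cx)$. We may replace $(f_n,g_n)$ by convex combinations of the pairs $(f_k,g_k)$, $k\ge n$, and pass to subsequences, without losing these properties.

By Mazur's lemma, we may thus assume that $(f_n,g_n)$ converges in $L^p(\cx)\times L^p(\cx)$ so fast that $f_n$ converges almost everywhere and $G:=\sup_ng_n\in L^p(\cx)$. By Lemma \ref{basic}(ii) and \eqref{equiv},
$$\sup_n|df_n(x)|\le2C(x)G(x)<\infty\quad\text{almost everywhere}.$$
Choose a measurable function $w>0$ with $wCG\in L^2(\cx)$. The sequence $\{w\,df_n\}$ is bounded in the Hilbert space $L^2(\cx;\ell^2)$. Applying Mazur's lemma again, we may assume that $df_n$ converges almost everywhere. The new functions $f_n$ still converge almost everywhere, have gradient $G$, and satisfy $|f_n|\le G$.

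Now let $n_k,m_k\to\infty$. By \eqref{equiv}, the differences $f_{n_k}-f_{m_k}$ satisfy the hypotheses of Lemma \ref{dct} with $g:=2G$. So they tend to $0$ in $\M$. Thus $\{f_n\}$ is a Cauchy sequence, and its limit lies in every $\mathcal C_n$. This proves reflexivity.

The closed unit ball of $\M$ is now weakly compact, and it injects continuously into the separable space $L^p(\cx)$. Its weak topology is therefore metrizable, and hence separable. It follows that $\M$ is separable. The proof of Theorem \ref{general} is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{porous} and Theorem \ref{general}, (i) implies (ii) and (iii), and (v) implies (i). Clearly (ii)$\Rightarrow$(iv)$\Rightarrow$(v) and (iii)$\Rightarrow$(v). It remains to show that (ii)$\Rightarrow$(vi)$\Rightarrow$(iii).

Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and let $g$ be a gradient of $f$. For almost every $x$, the mean of $|f-f(x)|$ over $B(x,r)$ is at most $2r\mathcal Mg(x)$. The assumptions on $S_k$ then give, for $d(x,x')\le2^{-k}$,
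$$|S_kf(x)-f(x)|\ls2^{-k}\mathcal Mg(x)\quad\text{and}\quad|S_kf(x)-S_kf(x')|\ls d(x,x')\mathcal Mg(x).$$
Using the first estimate at both points when $d(x,x')>2^{-k}$, we see that a fixed multiple of $\mathcal Mg$ is a gradient of $S_kf$. So $\{S_kf\}$ is bounded in $\M$ and tends to $f$ in $L^p(\cx)$. If $\M$ is reflexive, it converges to $f$ weakly.

In the same way, a multiple of $2^k\mathcal Mf$ is a gradient of $S_kf$ for each $f\in L^p(\cx)$. So $S_k:L^p(\cx)\to\M$ is bounded and has separable range. If (vi) holds, then these ranges span a dense subspace of $\M$, which gives (iii). This proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We first prove (i). In a Lipschitz differentiability space, porous sets are null by a theorem of Bate and Speight \cite{bs}, and $\M$ is reflexive by Lemma \ref{porous} and Theorem \ref{general}(i).

Conversely, suppose that porous sets are null. Then $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ almost everywhere; see \cite{mmpz,bs}. Consider the set of all $x$ such that $0<\mu(B(x,2r))\le k\mu(B(x,r))$ for every $r<1/k$. By the usual volume count, its subsets of sufficiently small diameter are geometrically doubling. So $\cx$ is countably doubling. If $\M$ is reflexive, Theorem \ref{general}(ii) and Lemma \ref{porous} now show that $\cx$ is a Lipschitz differentiability space.

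For (ii), we use the theorem of Marchese and Merlo \cite{mm}. It states that a Radon measure $\nu$ on $\rr^n$ is a sum of $k$-rectifiable measures, $0\le k\le n$, if and only if, for every Lipschitz $f$ and every $\ez>0$, there is a $u\in C^1(\rr^n)$ with $\nu(\{f\ne u\})<\ez$. If $\mu$ is such a sum, it therefore has the Rademacher property, with the identity as the only chart. Theorem \ref{general}(i) applies.

Suppose next that $M^{1,p}(\rr^n,\mu)$ has no subspace isomorphic to $\ell^\infty$. By Theorem \ref{general}, it is reflexive. Fix a ball $B$, an $\ez>0$ and a Lipschitz function $f$. After changing $f$ outside $B$, we may assume that it has compact support. Its mollifications are uniformly Lipschitz, are supported in a fixed ball, and converge uniformly to $f$. By Mazur's lemma, there are convex combinations $u_k$ of them such that $u_k\to f$ in $M^{1,p}(\rr^n,\mu)$ and $\nabla u_k$ converges in $L^2(\mu;\rr^n)$ to some $a$.

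Passing to a subsequence, we may assume that $\nabla u_k\to a$ almost everywhere and that $f-u_k$ has a gradient $g_k$ with $g_k\to0$ almost everywhere. By Egorov's theorem, both limits are uniform on a compact set $L\subset B$ that avoids the exceptional sets and has $\mu(B\setminus L)<\ez$. Then $a$ is continuous on $L$ and, for $x,y\in L$,
\begin{align*}
|f(y)-f(x)-a(x)\cdot(y-x)|&\le\sup_L(2g_k+|a-\nabla u_k|)\,|y-x|\\
&\quad+|u_k(y)-u_k(x)-\nabla u_k(x)\cdot(y-x)|.
\end{align*}
Hence the left-hand side is $o(|y-x|)$ uniformly on $L$. By Whitney's extension theorem, $f|_L$ has a $C^1$ extension. The theorem of Marchese and Merlo now shows that $\mu|_B$ is a sum of rectifiable measures. Since $B$ is arbitrary, so is $\mu$. This proves Corollary \ref{cor}.
\end{proof}

\begin{remark}
Theorem \ref{general}(ii) needs some doubling hypothesis. For a non-degenerate Gaussian measure on an infinite-dimensional Hilbert space, the Lusin--Lipschitz estimate of Ambrosio, Bru\`e and Trevisan \cite{abt} identifies $M^{1,2}$ with the Hilbert space $W^{1,2}$. However, any finite number of coordinates are independent, so $n_\mu=\infty$.
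\end{remark}

\section{Reflexivity of the endpoint Besov space}\label{s-besov}

In this section, $\cx$ is of homogeneous type, and we prove Theorem \ref{besov}. Each $E_k$ is a seminorm, and $E_k(f)\ls2^k\|f\|_p$ by the doubling condition. For $j\ge0$, take \eqref{pou} on $Y:=\cx$ with $r:=2^{-j-3}$, and define
$$P_jf:=\sum_{z\in Z}\frac{\theta_z}{\mu(B(z,r))}\int_{B(z,r)}f\,d\mu.$$

\begin{lemma}\label{smooth}
For $f\in L^p(\cx)$, the function $P_jf$ is Lipschitz on bounded sets, $\|P_jf\|_p\ls\|f\|_p$, and
$$2^j\|P_jf-f\|_p+\|\ell_\cx P_jf\|_p+\sup_{k\ge j+3}E_k(P_jf)\ls E_j(f).$$
\end{lemma}

\begin{proof}
The first two assertions follow from \eqref{pou} and doubling. Let $G(x)$ be $2^j$ times the mean of $|f-f(x)|$ over $B(x,2^{-j})$. Jensen's inequality gives $\|G\|_p\le E_j(f)$. If $z\in B(x,3r)$, then the mean of $f$ over $B(z,r)$ differs from $f(x)$ by at most a constant times $2^{-j}G(x)$. So \eqref{pou} gives
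$$|P_jf(x)-f(x)|\ls2^{-j}G(x)\quad\text{and}\quad|P_jf(x)-P_jf(y)|\ls d(x,y)G(x)$$
for $d(x,y)\le r$. The lemma follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{besov}]
The implication (i)$\Rightarrow$(ii) is proved like the separability in Theorem \ref{general}, and (ii)$\Rightarrow$(iii) is clear.

To prove (iii)$\Rightarrow$(iv), suppose that (iv) fails. For each $n$ there is an $f$ such that
$$A:=\|f\|_p+\liminf_kE_k(f)\in(0,\infty)\quad\text{and}\quad\sup_kE_k(f)>nA.$$
There are arbitrarily large $j$ with $E_j(f)\le A$, and $P_jf\to f$ in $L^p(\cx)$ along these $j$. By Lemma \ref{smooth}, for such a large $j$, the function $u:=P_jf$ satisfies
$$nA<\sup_kE_k(u)<\infty\quad\text{and}\quad\|u\|_p+\limsup_kE_k(u)\ls A.$$
After normalizing, we obtain functions $u_n$ with $\sup_kE_k(u_n)=1$ and $\|u_n\|_p+\limsup_kE_k(u_n)\to0$. Since $E_k(u_n)\ls2^k\|u_n\|_p$, we can choose inductively a subsequence $\{v_j\}$ and integers $0=k_0<k_1<\cdots$ such that
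$$\|v_j\|_p\le2^{-j-2}\quad\text{and}\quad E_k(v_j)\le2^{-j-2}\quad\text{for }k\notin[k_{j-1},k_j).$$
For $a\in\ell^\infty$, the series $v:=\sum_ja_jv_j$ converges in $L^p(\cx)$, with $\|v\|_p\le\|a\|_\infty/4$ and
$$\tfrac34\|a\|_\infty\le\sup_kE_k(v)\le\tfrac54\|a\|_\infty.$$
Thus (iii) fails.

Assume (iv), and let $\mathcal U$ be a free ultrafilter on $\nn$. Then $[\|f\|_p^p+\lim_{\mathcal U}E_k(f)^p]^{1/p}$ is an equivalent norm on the Banach space $\B$. For each $k$, the quantity $[\|f\|_p^p+E_k(f)^p]^{1/p}$ is the $L^p$ norm of a linear image of $f$. It therefore satisfies Clarkson's inequalities, and these pass to the limit. So the new norm is uniformly convex, and (i) holds.

It remains to prove (iv)$\Leftrightarrow$(v). Multiplying $P_jf$ by boundedly supported cut-off functions with small Lipschitz constants and using Lemma \ref{smooth}, we obtain
\begin{equation}\label{hb}
\|f\|_{H^{1,p}(\cx)}\ls\|f\|_p+\liminf_jE_j(f)\quad\text{for all }f\in L^p(\cx).
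\end{equation}
In particular, $\B\subset H^{1,p}(\cx)$. If (v) holds, the two norms are equivalent by the open mapping theorem, and \eqref{hb} gives (iv).

Conversely, if $f$ is Lipschitz with bounded support, Fatou's lemma gives $\limsup_kE_k(f)\le\|\ell_\cx f\|_p$. So (iv) implies $\sup_kE_k(f)\ls\|f\|_p+\|\ell_\cx f\|_p$ for these $f$. Each $E_k$ is continuous on $L^p(\cx)$, and hence $H^{1,p}(\cx)\subset\B$. This gives (v) and completes the proof of Theorem \ref{besov}.
\end{proof}

\end{document}
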